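\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\hhat}{\widehat h}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\Spec}{Spec}

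\begin{document}

\title[Dynamical relations in families of endomorphisms]{Small points and dynamical relations for families of endomorphisms of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ be families of endomorphisms of $\PP^N$ and $\PP^M$ over a variety $S$ defined over $\Qbar$. Let $a$ and $b$ be marked points whose canonical heights tend to zero along a generic sequence of parameters. For $N=M=\dim S=1$ and $f=g$, Ghioca, Hsia and Tucker conjectured that $a$ and $b$ satisfy a dynamical relation. We prove that a relation exists in all dimensions and degrees, provided that $a$ is nondegenerate, $b$ has maximal rank, and $\log|\Jac g|$ is not cohomologous to a constant. The last condition holds for every family with bifurcations, and an example on $\PP^3$ shows that it cannot be omitted.
\end{abstract}

\maketitle

\section{Introduction}

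In \cite{GHT}, Ghioca, Hsia and Tucker consider two families of rational maps over a curve, each with a marked point, and suppose that the canonical heights of both points tend to zero along an infinite sequence of parameters. Their main result \cite[Theorem 2.2]{GHT} is that the two points are then preperiodic at the same parameters. It extends work of Baker and DeMarco \cite{BD}, itself modelled on a theorem of Masser and Zannier \cite{MZ}. The result needs a curve with one puncture, constant resultants and a superattracting fixed point, and it gives no relation between the points. For a single family $f$, \cite[Conjecture 2.1]{GHT} predicts one: the pair should lie on a proper subvariety that is preperiodic under $(f,f)$. One two-parameter family on $\PP^2$ is treated in \cite[Theorem 1.4]{GHT}, again without a relation.

For maps of $\PP^1$ the problem is now well understood. Favre and Gauthier \cite{FG} solved it for polynomials, and Ji and Xie \cite{JX1} for critical points. Recently Ji and Xie \cite[Theorem 1.4]{JX2} proved the more general conjecture of DeMarco and Mavraki \cite{DM} for products of non-exceptional rational maps of equal degree, over any base; see also Bianchi and He \cite{BH}. The proofs for rational maps use the rigidity of local symmetries of Julia sets in one variable. On $\PP^N$ with $N\ge2$, the results that we know of concern either special classes of maps \cite{DFR,NZ} or general maps \cite{GT}. Here we obtain relations for families on projective spaces of any dimension.

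Let $S$ be a smooth irreducible quasiprojective variety of dimension $r\ge1$ over $\Qbar\subset\C$, with function field $F$. A \emph{family} of degree $d\ge2$ on $\PP^N$ is an $S$-endomorphism $f$ of $S\times\PP^N$ whose fibers $f_\la$ have degree $d$. A \emph{marked point} is a morphism $a:S\to\PP^N$. Both are defined over $\Qbar$. We put
$$a_n(\la)=f_\la^n(a(\la)),\qquad \hhat_a(\la)=\hhat_{f_\la}(a(\la)),\qquad T_a=\lim_{n\to\infty}d^{-n}a_n^*\omega,$$
where $\hhat_{f_\la}$ is the canonical height \cite{CS} and $\omega$ is the Fubini--Study form. We call $a$ \emph{nondegenerate} if $T_a^r\ne0$. Over a curve this just says that the degrees of the $a_n$ are unbounded, as is assumed in \cite{GHT}. We write $\delta(a)$ for the dimension of the Zariski closure of the orbit of $a$ in $\PP^N_F$.

Throughout, $b$ is a marked point for a second family $g$, of degree $e\ge2$ on $\PP^M$. A sequence in $S(\Qbar)$ is \emph{generic} if each proper subvariety contains only finitely many of its terms. A \emph{small sequence} for $(a,b)$ is a generic sequence along which $\hhat_a+\hhat_b\to0$. Finally, $L(g_\la)$ is the sum of the Lyapunov exponents of the equilibrium measure of $g_\la$.

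\begin{thm}\label{relation}
Assume that $a$ is nondegenerate, that $T_b^M\ne0$, and that $L(g_\la)$ is not constant on $S(\C)$. If $(a,b)$ has a small sequence, then there are integers $k,l\ge1$ with $d^k=e^l$ such that the Zariski closure in $(\PP^N\times\PP^M)_F$ of the orbit of $(a,b)$ under $(f^k,g^l)$ has dimension less than $\delta(a)+M$.
\end{thm}

This gives the conclusion of \cite[Conjecture 2.1]{GHT} in every dimension.

\begin{cor}\label{conj}
Let $\dim S=N$, and let $f$ be a family on $\PP^N$ for which $L(f_\la)$ is not constant. If two nondegenerate marked points $a,b$ of $f$ have a small sequence, then $(a,b)$ lies on a proper subvariety of $(\PP^N\times\PP^N)_F$ that is preperiodic under $(f,f)$.
\end{cor}

The function $L$ is nonconstant exactly when the family has bifurcations in the sense of \cite{BBD}. We use this only to exclude maps whose logarithmic Jacobian is cohomologous to a constant, and our main result (Theorem~\ref{main}) applies to constant families as well. Some exclusion is needed, even for a single map.

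\begin{prop}\label{counter}
There are a constant family $f$ on $\PP^3$ over $S=\PP^3$ and nondegenerate marked points $a,b$ that are preperiodic at the same Zariski dense set of parameters, while the orbit of $(a,b)$ under $(f,f)$ is Zariski dense in $(\PP^3\times\PP^3)_F$.
\end{prop}

As a complement, we show that the weaker conclusion of \cite[Theorem 2.2]{GHT} has no exceptions. That theorem follows by applying the next one twice.

\begin{thm}\label{heights}
Assume that $a$ is nondegenerate and that $(a,b)$ has a small sequence. Then there are a dense open set $U\subset S$ and a constant $C$ such that $\hhat_b\le C\hhat_a$ on $U(\Qbar)$. If $\la\in U(\C)$ and $a(\la)$ is preperiodic, then so is $b(\la)$. If $S$ is a curve, one can take $U=S$.
\end{thm}

Here is an explicit case. For $N=2$ it is the family of \cite[Theorem 1.4]{GHT}.

\begin{thm}\label{explicit}
Let $N\ge2$, and let $P_1,\dots,P_N\in\Qbar[x]$ have degree $d\ge3$. For $\la\in\bA^N$ let $f_\la$ be the extension to $\PP^N$ of
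$$(x_1,\dots,x_N)\mapsto\bigl(P_1(x_1)+\la_1x_2,\ P_2(x_2)+\la_2x_3,\ \dots,\ P_N(x_N)+\la_Nx_1\bigr).$$
If two constant points $a,b\in(\Qbar^*)^N$ have a small sequence, then they are preperiodic for the same $\la\in\C^N$, and $(a,b)$ lies on a proper subvariety that is preperiodic under $(f,f)$.
\end{thm}

Let us describe the proof of Theorem~\ref{relation}. Suppose that there is no relation, and choose $\la$ at random with respect to $T_a^r$. The equidistribution theorem of Yuan and Zhang \cite{YZ}, applied on the total space, shows that $a_m(\la)$ and $b_n(\la)$ become independent given $\la$, where $d^m\asymp e^n$. Applied on $S$, it shows that the measures $T_a^i\wedge T_b^{r-i}$ are proportional. An integration by parts turns this into a comparison between the derivatives of $a_m$ and $b_n$. So the Jacobian of $g$ along the second orbit is determined by the first orbit, up to finitely many choices and an essentially bounded error. As the orbits are independent, this Jacobian cannot fluctuate. Local symmetries of Julia sets play no role.

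The paper is organized as follows. Section~\ref{statements} states the general results and their limitations, and Section~\ref{notation} fixes notation. The independence is proved in Section~\ref{equi} and the comparison of derivatives in Section~\ref{growth}. They are combined in Section~\ref{process}. Section~\ref{exceptional} deals with exceptional maps, and Section~\ref{comparison} with Theorem~\ref{heights}. The remaining statements of this introduction are proved in Section~\ref{conclusion}.

\section{Statement of the main results}\label{statements}

The \emph{rank} $\rho(a)$ is the largest $i$ with $T_a^i\ne0$. We say that $b$ \emph{depends on} $a$ if, for some $k,l\ge1$, the closure of the orbit of $(a,b)$ under $(f^k,g^l)$ has dimension less than $\delta(a)+M$. A point of $S(\C)$ is \emph{generic} if it lies on no proper subvariety defined over $\Qbar$.

A real sequence $(s_k)_{k\ge0}$ is \emph{almost bounded} if the upper density of $\{k:|s_k|>R\}$ tends to $0$ as $R\to\infty$. We write $s\sim s'$ if $s-s'$ is almost bounded; this is an equivalence relation. Absolute values of determinants are taken in the Fubini--Study metrics.

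\begin{defn}\label{def}
Let $g$ be an endomorphism of $\PP^M_\C$ with equilibrium measure $\nu_g$, and let $1\le q\le M$. We call $g$ \emph{$q$-exceptional} if there is a real sequence $(c_k)$ with the following property. For each $y$ in a set of positive $\nu_g$-measure there are subspaces $W\subset V\subset T_y\PP^M$ with $\dim V/W\ge q$ such that
$$\log\bigl|\det\bigl(Dg^k:V/W\to Dg^k(V)/Dg^k(W)\bigr)\bigr|-c_k$$
is almost bounded. We call $g$ \emph{exceptional} if it is $M$-exceptional.
\end{defn}

\begin{thm}\label{main}
Assume that $(T_a+T_b)^r\ne0$ and that $q:=\rho(a)+\rho(b)-r\ge1$. If $(a,b)$ has a small sequence, then either $b$ depends on $a$, or $g_\la$ is $q$-exceptional for some generic $\la\in S(\C)$.
\end{thm}

When $q=M$ the second alternative can be tested.

\begin{thm}\label{criteria}
\begin{enumerate}
\item An endomorphism $g$ of $\PP^M_\C$ is exceptional if and only if $\log|\Jac g|=L(g)+u-u\circ g$ holds $\nu_g$-almost everywhere for some measurable function $u$.
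\item In that case $|\det Dg^n(p)|=\exp(nL(g))$ for every fixed point $p$ of $g^n$ that lies in the support of $\nu_g$ and outside the forward orbit of the critical values. If $M=1$, then $g$ is conjugate to a power map, a Chebyshev polynomial up to sign, or a Latt\`es map.
\item If $g$ is a family and $g_\la$ is exceptional for one generic $\la$, then $L(g_\la)$ is constant on $S(\C)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{full rank}
Theorem~\ref{relation} remains true if the hypothesis on $L$ is replaced by the weaker one that $g_\la$ is not exceptional for any generic $\la$.
\end{cor}

\begin{remarks}
(1) If $\rho(a)=N$ and $\rho(b)=M$, then $q\ge1$ says that $N+M>\dim S$. This is the whole range in which simultaneous preperiodicity is an unlikely intersection.

(2) In Corollary~\ref{conj}, an iterate of $(a,b)$ lies on a periodic subvariety $W$ of dimension $N+s<2N$ that dominates both factors. The fibers of $W$ over the first factor form a family of $s$-dimensional subvarieties that covers $\PP^N$ and is preserved by an iterate of $f$. If there is no such family with $0<s<N$, then $\dim W=N$, which is the dimension predicted in \cite{DM}.

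(3) We do not prove the full conjecture of \cite{DM}. We assume that $(T_a+T_b)^r\neq0$, and in general we do not determine the dimension of the orbit closure. We also have no analogue of Theorem~\ref{criteria} for $q<M$.
\end{remarks}

For $M=1$, Corollary~\ref{full rank} overlaps with the nondegenerate case of \cite[Theorem 1.4]{JX2}, which it reaches by another route. Theorem~\ref{heights} is known for rational maps over a curve; see Mavraki and Schmidt \cite{MS}. Its prototype in higher dimension is the theorem of Yuan and Zhang \cite{YZ17} on the common preperiodic points of two endomorphisms of one variety. Our proof uses Siegel's lemma in place of the Hodge index theorem.

\section{Notation and preliminaries}\label{notation}

Products of currents with continuous potentials give no mass to proper subvarieties, and $L(g_\la)$ is continuous in $\la$ \cite{DS}. So we may shrink $S$ in Theorems~\ref{main} and \ref{criteria}. Every point of $S$ has a neighborhood with the following properties, and we assume them for $S$ itself.

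The variety $S$ is closed in $\bA^s$, with coordinates $t=(t_1,\dots,t_s)$, and everything is defined over a number field $K$. The maps $f,g,a,b$ have homogeneous lifts $\tilde f,\tilde g,\tilde a,\tilde b$ with coefficients in $K[S]$ that are valid at every point of $S$. We put $\tilde a_n=\tilde f^n(\tilde a)$ and $\tilde b_n=\tilde g^n(\tilde b)$. We write $h$ for the absolute Weil height, $h(\la)$ for the height of $(1:t(\la))$, and $\omega_S$ for the restriction to $S$ of the Fubini--Study form of $\PP^s$.

By the Nullstellensatz, there is an integer $c\ge1$ such that at each place $v$ of $K$,
$$\bigl|\log\|\tilde f_\la(X)\|_v-d\log\|X\|_v\bigr|\le c\log\|(1,t(\la))\|_v+c_v,$$
with $c_v=0$ for almost all $v$. By telescoping, $G_{a,v}=\lim d^{-n}\log\|\tilde a_n\|_v$ exists, is continuous on $S(\C_v)$, and satisfies
\begin{equation}\label{green}
\bigl|\log\|\tilde a_n\|_v-d^nG_{a,v}\bigr|\le c\log\|(1,t)\|_v+c_v.
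\end{equation}
The height $\hhat_a$ is the weighted sum of the $G_{a,v}$, and $T_a=dd^cG_{a,v}$ at the place given by $K\subset\C$. After enlarging $c$ we get
\begin{equation}\label{callsilverman}
|h(a_n(\la))-d^n\hhat_a(\la)|\le c\,(h(\la)+1).
\end{equation}
The same holds for $b$.

Let $X$ be a normal projective variety with a birational morphism to the closure of $S$ in $\PP^s$ that is an isomorphism over $S$. We choose it so that the finitely many $a_n,b_n$ under discussion extend to $X$. For a vector of functions put $\pol(\xi)=-\min_i\Div(\xi_i)$, and let
$$H=\pol(1,t),\qquad A_n=\pol(\tilde a_n),\qquad B_n=\pol(\tilde b_n).$$
These Cartier divisors are base point free, supported on $X\setminus S$, and compatible with a change of $X$. The Nullstellensatz gives $-cH\le A_{n+1}-dA_n\le cH$. Hence, enlarging $c$ again,
\begin{equation}\label{divisors}
A_n\le cd^nH,\qquad B_n\le ce^nH,\qquad A_n\ge d^{n-m}(A_m-cH)\quad(n\ge m).
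\end{equation}
Guo's formula \cite{Guo} identifies the mass of a product of curvature currents of adelic line bundles with their geometric intersection number. Here it reads
\begin{equation}\label{mass}
\int_{S(\C)}T_a^i\wedge T_b^j\wedge\omega_S^{r-i-j}=\lim_{n\to\infty}d^{-ni}e^{-nj}A_n^i\cdot B_n^j\cdot H^{r-i-j}.
\end{equation}
We also use Siu's criterion \cite[Theorem 2.2.15]{Laz}: if $D,E$ are nef and $D^r>rD^{r-1}\cdot E$, then $D-E$ is big.

\begin{lemma}\label{ranks}
\begin{enumerate}
\item If $(T_a+T_b)^r\ne0$, then $T_a^i\wedge T_b^{r-i}\ne0$ for some $i\ge\rho(a)$, and also for some $i\le r-\rho(b)$.
\item If $T_b^M\ne0$, then the orbit of $b$ is Zariski dense in $\PP^M_F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $D_n=d^{-n}A_n+e^{-n}B_n$ and $\rho=\rho(a)$. The numbers $D_n^r$ have a positive limit, and the numbers $D_n^{r-1}\cdot H$ are bounded. So there is $\eps>0$ such that $D_n-\eps H$ is big for all large $n$. Thus $A_n^\rho\cdot D_n^{r-\rho}\ge\eps^{r-\rho}A_n^\rho\cdot H^{r-\rho}$, and \eqref{mass} gives $T_a^\rho\wedge(T_a+T_b)^{r-\rho}\ne0$. The second assertion follows by symmetry.

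(2) Suppose that the orbit lies on a hypersurface. After a linear change of coordinates and a shrinking of $S$, its equation has regular coefficients and is monic in the last variable. The first $M$ coordinates of $\tilde b_n$ then define a base point free divisor $B_n'$ with $B_n'\le B_n\le B_n'+c'H$, where $c'$ does not depend on $n$. It is pulled back from $\PP^{M-1}$, so $(B_n')^M=0$. Hence $B_n^M\cdot H^{r-M}=O(e^{n(M-1)})$, and $T_b^M=0$ by \eqref{mass}.
\end{proof}

\begin{lemma}\label{closure}
Let $\Phi$ be a finite endomorphism of a projective variety over $F$, and let $P$ be an $F$-point. For some $n\ge0$ and $p\ge1$, the closure $W$ of the $\Phi^p$-orbit of $\Phi^n(P)$ is irreducible and satisfies $\Phi^p(W)=W$. It has the same dimension as the closure of the full orbit of $P$.
\end{lemma}

\begin{proof}
Take $W$ minimal among these closures. By minimality $\Phi^p(W)=W$. An iterate of $\Phi^p$ then fixes a component through $\Phi^n(P)$, so $W$ is irreducible. The full orbit is covered by a finite set and finitely many images of $W$.
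\end{proof}

\begin{lemma}\label{degrees}
If $b$ has a Zariski dense orbit and depends on $a$, then the integers in the definition of dependence satisfy $d^k=e^l$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{closure} to $\Phi=(f^k,g^l)$ and $(a,b)$, and put $w=\dim W$. The projections of $W$ have dimensions $\delta(a)$ and $M$. If $L_1,L_2$ are the two hyperplane classes, then $L_1^i\cdot L_2^{w-i}\cdot W>0$ both for $i=\delta(a)$ and for $i=w-M<\delta(a)$. By the projection formula, $(d^{ki}e^{l(w-i)})^p=\deg(\Phi^p|_W)$ for both values of $i$.
\end{proof}

\section{Heights and equidistribution}\label{equi}

We use the following theorem of Yuan and Zhang.

\begin{thm}[{\cite[Theorems 5.3.3, 5.4.3 and 6.1.1]{YZ}}]\label{YZ}
Let $Y$ be a smooth geometrically irreducible quasiprojective variety of dimension $n$ over $K$. Let $c_1,\dots,c_p$ be marked points of families over $Y$, all defined over $K$, with $(\sum T_{c_i})^n\ne0$. Suppose that $\sum\hhat_{c_i}\to0$ along a generic sequence. Then the Galois orbits of that sequence equidistribute to a probability measure on $Y(\C)$, and every product of $n$ of the currents $T_{c_i}$ (repetitions allowed) is a constant multiple of this measure.
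\end{thm}

Indeed, for positive integers $k_i$ the height $\sum k_i\hhat_{c_i}$ comes from a nef adelic line bundle of positive degree, for which $Y$ has height zero. So the limit is proportional to $(\sum k_iT_{c_i})^n$. The last assertion follows by varying the $k_i$.

From here to the end of Section~\ref{process} we assume the hypotheses of Theorem~\ref{main}, and we assume that \emph{$b$ does not depend on $a$}. Let $\mu$ be the measure on $S(\C)$ that Theorem~\ref{YZ} attaches to $a$ and $b$.

Replacing $f$ by an iterate and $a$ by some $a_n$ preserves these assumptions. By Lemma~\ref{closure} we may thus suppose that the orbit closure $Z$ of $a$ is irreducible, with $f(Z)=Z$. Let $\cZ$ be its closure in $S\times\PP^N$, and let $Y=\cZ\times\PP^M$. Put $m(n)=\lfloor n\log e/\log d\rfloor$ and
$$\gamma_n:S\to Y,\qquad \gamma_n(\la)=\bigl(\la,a_{m(n)}(\la),b_n(\la)\bigr).$$
The next lemma adapts the weak dynamical Mordell--Lang theorem \cite{BGT}.

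\begin{lemma}\label{generic}
There is a set $\cN$ of integers of density one such that each proper subvariety of $Y$ over $\Qbar$ contains $\gamma_n(S)$ for only finitely many $n\in\cN$.
\end{lemma}

\begin{proof}
Put $P_n=(a_{m(n)},b_n)$. There are countably many closed sets $W\subsetneq Z\times\PP^M$ over $F$, so it is enough to show that $I(W)=\{n:P_n\in W\}$ has density zero for each of them. If not, take $W$ minimal such that $I(W)$ has positive upper density.

There are arbitrarily large $l$ for which $\{n:n,n+l\in I(W)\}$ has positive upper density. Fix one. The difference $m(n+l)-m(n)$ takes at most two values, both positive, so it equals some $k\ge1$ on a subset of positive upper density. Put $\Phi=(f^k,g^l)$. On that subset $P_n\in W\cap\Phi^{-1}(W)$, so minimality gives $\Phi(W)\subset W$. Hence $W$ contains the $\Phi$-orbit of some $P_n$. That orbit is the image of the $\Phi$-orbit of $(a,b)$ under a finite map. Therefore $b$ depends on $a$, a contradiction.
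\end{proof}

\begin{prop}\label{independence}
As $n\to\infty$ in $\cN$, the measures $(\gamma_n)_*\mu$ converge to a probability measure $\Pi$ on $Y(\C)$ that gives no mass to proper subvarieties. If $(\la,x,y)$ has law $\Pi$, then the conditional law of $y$ given $(\la,x)$ is $\nu_{g_\la}$.
\end{prop}

\begin{proof}
The smooth locus of $Y$ carries four marked points: $a$, $b$ and the coordinates $x$, $y$. Consider the measure $\Theta\wedge T_y^M$, where $\Theta=(T_a+T_b)^r\wedge T_x^{\dim Z}$ is a product of top degree on $\cZ$. Each factor is a limit of smooth forms with locally uniformly convergent potentials. Apply Fubini's theorem to these forms and pass to the limit, first in $\Theta$ and then in $T_y$. This shows that
$$\Theta\wedge T_y^M=\int\delta_{(\la,x)}\otimes\nu_{g_\la}\,d\Theta(\la,x),$$
and that $\Theta$ projects to $(\deg Z)(T_a+T_b)^r$ on $S(\C)$. In particular the measure is finite and nonzero. Let $\Pi$ be its normalization.

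Let $(\la_j)$ be the small sequence. For fixed $n$, the four heights of $\gamma_n(\la_j)$ tend to zero as $j\to\infty$, and the Galois orbits of these points equidistribute to $(\gamma_n)_*\mu$. Choose $j(n)$ growing fast enough. By Lemma~\ref{generic}, the points $\gamma_n(\la_{j(n)})$ with $n\in\cN$ then form a generic sequence in $Y$. Their heights tend to zero, and so does the distance from their Galois orbit measures to $(\gamma_n)_*\mu$, in a metric for weak convergence. Theorem~\ref{YZ} finishes the proof.
\end{proof}

\section{Growth of the derivatives of the iterates}\label{growth}

On $S(\C)$ consider the smooth semipositive forms
$$\alpha_n=d^{-m(n)}a_{m(n)}^*\omega,\qquad\beta_n=e^{-n}b_n^*\omega,\qquad\Omega_n=\alpha_n+\beta_n+\omega_S.$$
Exponential growth rates of such derivatives are studied in \cite{DGV,JX2}. We need a comparison up to a bounded factor.

\begin{prop}\label{tight}
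Let $i+j=r$ and $T_a^i\wedge T_b^j\ne0$. For each $\eps>0$ there is $R$ such that, for all large $n$, we have $\Omega_n^r\le R\,\alpha_n^i\wedge\beta_n^j$ outside a set of $\mu$-measure at most $\eps$.
\end{prop}

\begin{proof}
Put $\psi_n=\log\bigl(\Omega_n^r/(\alpha_n^i\wedge\beta_n^j)\bigr)\in[0,\infty]$. Let $\chi\ge0$ be smooth, with compact support in a small coordinate ball. Since $T_a^i\wedge T_b^j$ is a positive multiple of the probability measure $\mu$, it suffices to prove that
\begin{equation}\label{goal}
\int\chi\min(\psi_n,e^n)\,T_a^i\wedge T_b^j=O(1).
\end{equation}
With $\alpha_n^i\wedge\beta_n^j$ in place of $T_a^i\wedge T_b^j$ this is clear: as $\psi_n\le\exp\psi_n$, the integral is at most $\int\chi\,\Omega_n^r$, which is bounded. It remains to estimate the difference between the two integrals.

Let $dV$ be the volume form of the coordinates, and put, with Euclidean norms,
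$$w_n=4r\log\bigl(\|\tilde a_{m(n)}\|\,\|\tilde b_n\|\,\|(1,t)\|\bigr).$$
If $\xi$ is a nowhere zero holomorphic vector, then $\|\xi\|^4dd^c\log\|\xi\|$ is a constant times $\sum\sqrt{-1}\,\theta_{kl}\wedge\overline{\theta_{kl}}$, where $\theta_{kl}=\xi_kd\xi_l-\xi_ld\xi_k$. Take any product of $r$ of the forms $\alpha_n,\beta_n,\omega_S$, and multiply its density by $\exp w_n$. The result is a sum of squared moduli of holomorphic functions. Therefore
$$P_n=e^{-n}\Bigl(\log\frac{\Omega_n^r}{dV}+w_n\Bigr),\qquad Q_n=\max\Bigl\{e^{-n}\Bigl(\log\frac{\alpha_n^i\wedge\beta_n^j}{dV}+w_n\Bigr),\,P_n-1\Bigr\}$$
are continuous and plurisubharmonic, and $\min(\psi_n,e^n)=e^n(P_n-Q_n)$.

By \eqref{green}, $\log\|\tilde a_{m(n)}\|$ and $\log\|\tilde b_n\|$ are $O(e^n)$ on compact sets. Cauchy's estimates then bound $P_n$ from above, and the inequality $\Omega_n\ge\omega_S$ bounds it from below. So $P_n$ and $Q_n$ are uniformly bounded on the ball. It follows that $\phi_n=\chi(P_n-Q_n)$ is a difference of two uniformly bounded continuous plurisubharmonic functions. To see this, write $\chi$ as a difference of nonnegative smooth plurisubharmonic functions, add a constant to make $P_n$ and $Q_n$ nonnegative, and use $2uv=(u+v)^2-u^2-v^2$.

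Again by \eqref{green}, $T_a^i\wedge T_b^j-\alpha_n^i\wedge\beta_n^j$ is a sum of $r$ terms $dd^cu\wedge\Xi$. Here $u=O(e^{-n})$ is a difference of continuous plurisubharmonic functions, and $\Xi$ is a product of $r-1$ positive closed currents with uniformly bounded potentials. Integration by parts and the Chern--Levine--Nirenberg inequality give
$$\int\phi_n\,dd^cu\wedge\Xi=\int u\,dd^c\phi_n\wedge\Xi=O(e^{-n}).$$
Multiplying by $e^n$ proves \eqref{goal}.
\end{proof}

\section{Proof of the main theorem}\label{process}

Let $V_n(\la)$ be the image of the differential of $\gamma_n$ at $\la$. It is an $r$-plane tangent to $S\times\PP^N\times\PP^M$. Put
$$\zeta_n(\la)=\bigl(\gamma_n(\la),\,V_n(\la),\,m(n+1)-m(n)\bigr),$$
with $\zeta_n=\zeta_0$ for $n<0$. Choose $\la$ with law $\mu$ and, independently, $n$ uniformly in $\{1,\dots,n_0\}$. The laws of $(\zeta_{n+k}(\la))_{k\in\Z}$ are tight, because the space of values is proper over $S(\C)$. A limit along a sequence $n_0\to\infty$ is a stationary process, which we write as
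$$(\la,x_k,y_k,V_k,\epsilon_k)_{k\in\Z}.$$
Let $\cB$ be the shift-invariant $\sigma$-algebra generated by $\la$ and all the $x_k$ and $\epsilon_k$.

Closed conditions pass to the limit. So, almost surely, $V_k$ is tangent to $Y$, the map $(f^{\epsilon_k},g)$ sends $(\la,x_k,y_k)$ to $(\la,x_{k+1},y_{k+1})$, and its differential sends $V_k$ into $V_{k+1}$.

\begin{lemma}\label{limit}
\begin{enumerate}
\item Each $(\la,x_k,y_k)$ has law $\Pi$, and the conditional law of $y_0$ given $\cB$ is $\nu_{g_\la}$.
\item Almost surely $V_k\subset T_{x_k}\PP^N\oplus T_{y_k}\PP^M$, and its projections $V_k'$ and $V_k''$ to the two summands satisfy $\dim V_k'\ge\rho(a)$ and $\dim V_k''\ge\rho(b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The increments of $m$ do not depend on $\la$. So Proposition~\ref{independence} shows that $(\la,x_k,y_k)$ has law $\Pi$ and is independent of the sequence $\epsilon$. Given $(\la,x_{-k},\epsilon)$, the point $y_{-k}$ therefore has law $\nu_{g_\la}$, and so does $y_0=g_\la^k(y_{-k})$. The corresponding $\sigma$-algebras increase to $\cB$ as $k\to\infty$.

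(2) Let $\omega_1,\omega_2$ be the Fubini--Study forms of $\PP^N$ and $\PP^M$, and let $i,j,\eps,R$ be as in Proposition~\ref{tight}. Since $1\le e^n/d^{m(n)}<d$, the inequality in that proposition implies that
$$(\omega_1+\omega_2+\tau\omega_S)^r\le d^rR\,\omega_1^i\wedge\omega_2^j\quad\text{on }V_n(\la),\qquad 0\le\tau\le e^n.$$
For each $\tau$ this is a closed condition. So with probability at least $1-\eps$ it holds on $V_k$ for all $\tau\ge0$. Taking $\tau=1$ shows that $\omega_1^i\wedge\omega_2^j\ne0$ on $V_k$. Hence $\dim V_k'\ge i$ and $\dim V_k''\ge j$, and $\omega_1+\omega_2$ is positive definite on $V_k$. Letting $\tau\to\infty$ then shows that $\omega_S$ vanishes on $V_k$. Now let $\eps\to0$ and use Lemma~\ref{ranks}(1).
\end{proof}

Let $E_k\supset V_k'$ be the intersection of $T_{x_k}\PP^N$ with the tangent space of $\cZ$. The finite maps induced by $f$ on $\cZ$ and by $g$ on $S\times\PP^M$ are \'etale outside proper subvarieties, to which $\Pi$ gives no mass. So, almost surely, for every $k\ge0$ the map $Dg_\la^k(y_0)$ is invertible and
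$$\Lambda_k:=Df_\la^{\epsilon_0+\dots+\epsilon_{k-1}}(x_0):E_0\to E_k$$
is injective. It follows that these maps carry $V_0,V_0',V_0''$ isomorphically onto $V_k,V_k',V_k''$. By counting dimensions, the same holds for $W_k'=V_k\cap T_{x_k}\PP^N$ and $W_k''=V_k\cap T_{y_k}\PP^M$.

The plane $V_k$ induces an isomorphism $\iota_k:V_k'/W_k'\to V_k''/W_k''$ between spaces of dimension $\dim V_k'+\dim V_k''-r\ge q$. Put
$$v_k=\log|\det\Lambda_k|_{V_0'}|,\qquad w_k=\log|\det\Lambda_k|_{W_0'}|,\qquad j_k=\log|\det Dg_\la^k|_{V_0''/W_0''}|.$$
Since $Dg_\la^k\circ\iota_0=\iota_k\circ\Lambda_k$, we have $j_k=v_k-w_k+\log|\det\iota_k|-\log|\det\iota_0|$. By Birkhoff's theorem, a real stationary sequence is almost surely almost bounded. Thus
\begin{equation}\label{cohomologous}
j\sim v-w\quad\text{almost surely}.
\end{equation}

Now take finitely many copies of the process that agree on $\cB$ and are conditionally independent given $\cB$. The joint process is again stationary. We index the copies by a superscript. The next lemma is a form of Furstenberg's lemma on invariant measures on projective spaces \cite{Fu}.

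\begin{lemma}\label{classes}
Almost surely the sequences $v^s$ lie in at most $2^N$ classes for $\sim$, and so do the sequences $w^s$.
\end{lemma}

\begin{proof}
Let $\ell_k^s$ be the top exterior power of $(V_k')^s$. It is a line in the exterior algebra of $E_k$, which has dimension at most $2^N$. The injective map induced by $\Lambda_k$ is the same for all copies, and it sends $\ell_0^s$ to $\ell_k^s$.

Suppose that $(\ell_0^s)_{s\in I}$ is a minimal linearly dependent family; this event is shift-invariant. For each $k$ there is then a relation $\sum_{s\in I}\xi_k^s=0$ with $0\ne\xi_k^s\in\ell_k^s$, unique up to a common factor. For $s,s'\in I$, the sequence $\sigma_k=\log(\|\xi_k^s\|/\|\xi_k^{s'}\|)$ is therefore well defined and stationary. We may take $\xi_k^s=\Lambda_k\xi_0^s$, so $v_k^s-v_k^{s'}=\sigma_k-\sigma_0$ and $v^s\sim v^{s'}$.

Hence copies with pairwise inequivalent sequences $v^s$ have linearly independent lines, and there are at most $2^N$ of them. The proof for $w$ is the same.
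\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $4^N+1$ copies. By \eqref{cohomologous} and Lemma~\ref{classes}, almost surely two of the sequences $j^s$ are equivalent. By symmetry, $j^1\sim j^2$ with positive probability. Almost every $\la$ is generic. By Fubini's theorem and Lemma~\ref{limit}(1), we can therefore fix a value of $(\la,x,\epsilon)$ with $\la$ generic, and a value $c$ of $j^2$, with the following properties. Conditionally, $y_0^1$ has law $\nu_{g_\la}$, and $j^1\sim c$ with positive probability. This event contains a compact set of positive probability. The image of that set under $y_0^1$ shows that $g_\la$ is $q$-exceptional.
\end{proof}

\section{Exceptional maps}\label{exceptional}

Let $g$ be an endomorphism of $\PP^M_\C$ of degree $e\ge2$. Write $\nu=\nu_g$, let $J$ be its support, and put $\varphi=\log|\Jac g|$ and $S_k\varphi=\sum_{i<k}\varphi\circ g^i$. For a fixed point $p$ of $g^n$ put $D_n(p)=\det Dg^n(p)$. We use the following facts, for which \cite{DS} is a general reference.
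\begin{enumerate}
\item[(a)] The measure $\nu$ is mixing, $g^*\nu=e^M\nu$, and $\varphi\in L^1(\nu)$ has integral $L=L(g)>0$. The preimages of any point outside the forward orbit of the critical values equidistribute to $\nu$.
\item[(b)] For almost every backward orbit $(y_{-n})$, the inverse branches of all the $g^n$ along it are defined on one ball around $y_0$, and the diameters of their images decrease exponentially \cite{BrD}.
\item[(c)] If $\mathcal R_n$ is the set of repelling fixed points of $g^n$ in $J$, then $e^{-Mn}\sum_{p\in\mathcal R_n}\delta_p\to\nu$ \cite{BrD}. The mean of $\frac1n\log|D_n|$ over $\mathcal R_n$ tends to $L$ \cite[Theorem 1.5]{BDM}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{criteria}(1)]
This is an instance of the theory of tight cocycles \cite{MoS}; here is a direct proof. If $\varphi=L+u-u\circ g$, take $c_k=kL$.

Conversely, let $g$ be exceptional. The set of $y$ with $(S_k\varphi(y))\sim(c_k)$ is invariant up to a null set, so it has full measure. For almost every $(y,y')$ let $U(y,y')$ be the infimum of the numbers $\tau$ for which $\{k:S_k\varphi(y)-S_k\varphi(y')>\tau\}$ has upper density at most $1/2$. This function is finite and measurable, and
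$$U(y,y')=\varphi(y)-\varphi(y')+U(gy,gy').$$
So $U(y,y')+U(y',y'')-U(y,y'')$ is invariant, hence constant by mixing. Fixing a typical $y''$ gives $U(y,y')=u(y)-u(y')+\mathrm{const}$. Then $\varphi-u+u\circ g$ is constant, and the constant is $L$ by Birkhoff's theorem.
\end{proof}

The next argument goes back to Liv\v sic \cite{Liv}.

\begin{lemma}\label{livsic}
If $\varphi=L+u-u\circ g$, then there is a ball $B$ with $\nu(B)>0$ on which $u$ agrees almost everywhere with a continuous function. Moreover $|D_n(p)|=\exp(nL)$ for every fixed point $p$ of $g^n$ in $B\cap J$.
\end{lemma}

\begin{proof}
For a ball $B$, let $\cC$ be the set of sequences $(h_n)$ of inverse branches of $g^n$ on $B$ with $g\circ h_{n+1}=h_n$. The map $(h,z)\mapsto(h_n(z))$ embeds $\cC\times B$ in the space of backward orbits. We have $\nu(h_n(E))=e^{-Mn}\nu(E)$ for $E\subset B$, and distinct branches have disjoint images. So the natural lift of $\nu$ restricts to a product measure $\pi\otimes\nu|_B$ on $\cC\times B$.

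Call $h$ \emph{good} if the diameter of $h_n(B)$ tends to zero and the oscillations of $\varphi$ on the sets $h_n(B)$ have a finite sum. Almost surely $\varphi(y_{-n})=o(n)$, and $|\Jac g|$ is Lipschitz. So by (b) there is a ball $B$, taken from a countable basis, for which $\{h\text{ good}\}\times B$ has positive measure.

For almost every $(h,z,z')$ with $h$ good,
$$u(z)-u(z')=u(h_nz)-u(h_nz')-\sum_{k=1}^n\bigl(\varphi(h_kz)-\varphi(h_kz')\bigr).$$
The image of $\pi\otimes\nu|_B$ under $(h,z)\mapsto h_nz$ is at most $\nu$. By Lusin's theorem, $u(h_nz)-u(h_nz')$ therefore tends to zero in measure. The series converges uniformly in $z$. Fixing a typical $(h,z')$ gives the continuous version of $u$.

With this version, $|\Jac g^n|=\exp(nL+u-u\circ g^n)$ almost everywhere near $p$. Both sides are continuous and $p\in J$, so the identity holds at $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criteria}(2)]
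By (a), $p=g^k(p')$ for some $p'\in B\cap J$, and $g^k$ is locally biholomorphic at $p'$. Since $u\circ g^k=u+kL-S_k\varphi$, the function $u$ has a continuous version near $p$. The last step of the previous proof then applies.

If $M=1$, the sums $S_k\varphi-kL$ are tight, so the variance in the central limit theorem of \cite{PUZ} vanishes. Zdunik \cite{Zd} proved that this happens only for critically finite maps with parabolic orbifold. These are the maps listed.
\end{proof}

\begin{lemma}\label{concentration}
For any $g$ and any $\eps>0$, the map $g^n$ has $(1-o(1))e^{Mn}$ distinct fixed points $p$ with $\bigl|\frac1n\log|D_n(p)|-L\bigr|\le\eps$.
\end{lemma}

\begin{proof}
The subset of $\mathcal R_n$ on which $\frac1n\log|D_n|>L+\eps$ is invariant under $g$. Suppose that its proportion does not tend to zero. By (c) and ergodicity, its uniform measures then tend to $\nu$ along a subsequence. This contradicts the upper semicontinuity of $\varphi$. So the proportion tends to zero for every $\eps$. The function $\frac1n\log|D_n|$ is uniformly bounded on $\mathcal R_n$ and its mean tends to $L$, so the lemma follows.
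\end{proof}

In the next proof we treat a map and its complex conjugate as one algebraic object, as Ji and Xie do for the length spectrum in \cite{JX3}.

\begin{proof}[Proof of Theorem~\ref{criteria}(3)]
Evaluation at $\la$ embeds $\Qbar[S]$ in $\C$. Put $\kappa=\exp(2L(g_\la))$. Choose a finitely generated $\Qbar$-algebra $R\subset\C$ that contains $\Qbar[S]$, its complex conjugate and $\kappa^{\pm1}$, and for which $S'=\Spec R$ is smooth. Both $g=g_\la$ and its complex conjugate $g'$ are endomorphisms of $\PP^M_R$.

The fixed point scheme of $g^n$ is finite over $R$ and is a local complete intersection. It is therefore flat, of degree $1+e^n+\dots+e^{Mn}$. In particular the fixed points $p$, and the numbers $D_n(p)$, are defined over the integral closure $\overline R$ of $R$ in $\C$. The same holds for the corresponding numbers $D_n'(p')$ of $g'$.

Let $\cP_n$ be the set of fixed points $p$ of $g^n$ such that $D_n(p)D_n'(p')=\kappa^n$ for some fixed point $p'$ of $(g')^n$. By Lemma~\ref{livsic} it contains $\mathcal R_n\cap B$, so $\#\cP_n\gg e^{Mn}$. It is stable under the Galois group of the fraction field of $R$, and each $D_n(p)$ with $p\in\cP_n$ is a unit of $\overline R$. Hence $N_n=\prod_{p\in\cP_n}D_n(p)$ is a unit of $R$, and
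$$\ell_n=\frac{\log|N_n|}{n\,\#\cP_n}$$
is pluriharmonic on $S'(\C)$.

Let $s\in S'(\C)$, and extend it to a homomorphism $\overline R\to\C$. The specializations of $D_n(p)$ and $D_n'(p')$ have modulus at most $C(s)^n$, with $C$ locally bounded. So for $p\in\cP_n$ the numbers $\frac1n\log|D_n(p)(s)|$ are bounded above and below, locally uniformly in $s$. By flatness, every fixed point of $g_s^n$ is the specialization of a fixed point of $g^n$. Thus all but $o(e^{Mn})$ points of $\cP_n$ specialize to the points that Lemma~\ref{concentration} provides for $g_s$.

It follows that $\ell_n(s)\to L(g_s)$, with locally uniform bounds. So $L(g_s)$ is a positive pluriharmonic function on a connected quasiprojective manifold, and is therefore constant. Since $S'\to S$ is dominant and $L$ is continuous, it is constant on $S(\C)$.
\end{proof}

\section{Comparison of the two heights}\label{comparison}

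In this section we prove Theorem~\ref{heights}, with the notation of Section~\ref{notation}.

By \eqref{divisors} and \eqref{mass}, $A_m^r\gg d^{mr}$ and $A_m^{r-1}\cdot H\ll d^{m(r-1)}$. By Siu's criterion we can fix $m$, an integer $\ell\ge1$ and a nonzero $u\in K[S]$ with
$$\Div(u)+\ell\bigl(A_m-(c+1)H\bigr)\ge0.$$
Let $U=\{u\ne0\}\subset S$. On $U(\Qbar)$ we have $h\circ a_m\ge(c+1)h-O(1)$. So \eqref{callsilverman} gives the well-known inequality
\begin{equation}\label{bounded}
h\le d^m\hhat_a+O(1)\quad\text{on }U(\Qbar).
\end{equation}
Also, \eqref{divisors} gives
\begin{equation}\label{room}
d^{n-m}\Div(u)+\ell A_n\ge\ell d^{n-m}H\qquad(n\ge m).
\end{equation}

\begin{prop}\label{domination}
For every $\la_0\in U(\Qbar)$ we have $\hhat_b(\la_0)\le M(c+1)d^m\,\hhat_a(\la_0)$.
\end{prop}

\begin{proof}
Enlarge $K$ so that $\la_0\in U(K)$. Fix $n\ge m$, and let $D$ be a multiple of $\ell d^ne^n$ that is large in terms of $n$. The constants $C_1,C_2,\dots$ depend on neither $n$ nor $D$.

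Let $y_0,y_1$ be two coordinates of $\tilde b_n$ with $y_0(\la_0)\ne0$. Put $x=\tilde a_n\otimes(1,t)$, and let $R_k\subset K[S]$ be the span of the monomials of degree $k$ in the coordinates of $x$. The morphism defined by $x$ maps $X$ onto a projective variety $X'$, and it is an isomorphism above the image of $S$. So some $\eta\in R_{k_0}$ with $\eta(\la_0)\ne0$ annihilates $x_*\mathcal O_X/\mathcal O_{X'}$. Consequently
\begin{equation}\label{conductor}
\eta\cdot H^0\bigl(X,k_1(A_n+H)\bigr)\subset R_{k_0+k_1}\quad\text{for large }k_1.
\end{equation}
Take $k_1=(c+1)d^{m-n}D$, $k=k_0+k_1$ and $j=e^{-n}D$. By \eqref{divisors}, $\dim R_k\le C_1D^r$. Choose a basis of $R_k$ consisting of monomials, and use it to define heights on $R_k^2$. Consider
$$\cK=\{(P,P')\in R_k^2:\ Py_1^j=P'y_0^j\}.$$

\emph{Step 1: $\cK$ separates jets.} Let $p$ be a polynomial of degree at most $D$ in $t$. By \eqref{divisors} and \eqref{room}, the functions $u^{(c+1)D/\ell}p\,y_i^j$ are sections of $k_1A_n$ for $i=0,1$. So \eqref{conductor} shows that $\eta u^{(c+1)D/\ell}p\cdot(y_0^j,y_1^j)\in\cK$. Let $\mathfrak m$ be the maximal ideal of $\la_0$. For $\tau\le D$, the map $(P,P')\mapsto P$ therefore sends $\cK$ onto $K[S]/\mathfrak m^{\tau+1}$, which has dimension at least $(\tau+1)^r/r!$.

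\emph{Step 2: $\cK$ has a small basis.} Any tail of the small sequence is Zariski dense, so $\cK\otimes\Qbar$ is defined by the linear equations obtained by evaluating at its terms. By \eqref{bounded} and \eqref{callsilverman}, far enough along the sequence the points $x(\la)$ and $b_n(\la)$ have height at most $C_2$. Each equation then has height at most $C_2(k+j)$, and at most $2C_1D^r$ of them are needed. By duality and Hadamard's inequality, the subspace $\cK$ has height at most $C_32^{-n}D^{r+1}$.

By the Bombieri--Vaaler form of Siegel's lemma \cite[Theorem 2.9.4]{BG}, a $K$-subspace has a basis whose heights add up to at most the height of the subspace plus $O_K(1)$ times its dimension. So $\cK$ has a basis of total height at most $C_42^{-n}D^{r+1}$.

Put $\theta=2^{-n/(r+1)}$. By Step 1, at least $(\theta D)^r/r!$ of the basis vectors have a first entry that vanishes to order at most $\theta D$ at $\la_0$. One of these, say $(P,P')$, has height at most $C_5\theta D$.

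\emph{Step 3: leading coefficients.} Choose local parameters $z_1,\dots,z_r$ at $\la_0$ among the $t_i-t_i(\la_0)$. There is a finite set of places $\Sigma$, independent of $n$ and containing the archimedean ones, with the following property. For $v\notin\Sigma$ the Taylor coefficients of $x$ are $v$-integral and $G_{a,v}(\la_0)=0$.

Let $\eps>0$. By \eqref{green} and the continuity of $G_{a,v}$, for each $v\in\Sigma$ there is a polydisc around $\la_0$, independent of $n$, on which
$$\log\|x\|_v\le d^n\bigl(G_{a,v}(\la_0)+\eps/\#\Sigma\bigr)+O_\eps(1).$$
Let $P_\alpha$ be a nonzero Taylor coefficient of $P$ of lowest order, so that $|\alpha|\le\theta D$. The equation defining $\cK$ gives $P_\alpha'/P_\alpha=(y_1/y_0)(\la_0)^j$. Bound $P_\alpha$ and $P_\alpha'$ by Cauchy's inequality at the places in $\Sigma$, and by integrality at the others. Summing over all places gives
$$j\,h\Bigl(\frac{y_1}{y_0}(\la_0)\Bigr)\le kd^n\bigl(\hhat_a(\la_0)+\eps\bigr)+O_\eps(\theta D+k+\log D),$$
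with an implied constant independent of $n$ and $D$.

Divide by $D$, let $D\to\infty$, and add over the $M$ choices of $y_1$. We obtain
$$e^{-n}h(b_n(\la_0))\le M(c+1)d^m\bigl(\hhat_a(\la_0)+\eps\bigr)+O_\eps(\theta+d^{-n}).$$
Now let $n\to\infty$, and then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{heights}]
The inequality is Proposition~\ref{domination}. For $n\ne n'$, the subvariety $\{a_n=a_{n'}\}$ of $U$ has bounded height by \eqref{bounded}, so it is finite. Hence every $\la\in U(\C)$ at which $a$ is preperiodic is algebraic. At such a point $\hhat_b(\la)=0$, so $b(\la)$ is preperiodic.

On a curve a big divisor is ample, so $u$ can be chosen nonzero at any given point. Finitely many of the resulting open sets cover the original curve.
\end{proof}

\begin{remark}
In higher dimension one cannot always take $U=S$. Let $f=g$ be the squaring map of $\PP^2$, and put $a=[1:s:st]$ and $b=[1:s:t]$ over $\bA^2$. Both points are nondegenerate, and both are preperiodic at all pairs of roots of unity. At $(s,t)=(0,2)$ only $a$ is preperiodic.
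\end{remark}

\section{Consequences and examples}\label{conclusion}

\begin{proof}[Proofs of Corollary~\ref{full rank}, Theorem~\ref{relation} and Corollary~\ref{conj}]
If $\rho(a)=r$ and $\rho(b)=M$, then $q=M$. So under the hypotheses of Corollary~\ref{full rank}, Theorem~\ref{main} shows that $b$ depends on $a$. Lemmas~\ref{ranks}(2) and \ref{degrees} give $d^k=e^l$. Theorem~\ref{relation} follows by Theorem~\ref{criteria}(3).

If $f=g$, then $k=l$. By Lemma~\ref{closure}, an iterate of $(a,b)$ lies on a proper periodic subvariety. A component of a preimage of that subvariety contains $(a,b)$ and is preperiodic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{explicit}]
By induction on $n\ge1$, and since $d\ge3$, the part of highest degree of the $i$-th coordinate of $a_n$ is a nonzero multiple of $\la_i^{d^{n-1}}$. The same holds for $b$. So $A_n=B_n=d^{n-1}H$ on $\PP^N$, and both points are nondegenerate by \eqref{mass}. In Section~\ref{comparison} we can take $u=1$, which proves the first assertion.

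For the second assertion we show that $L(f_\la)$ is unbounded. Let $c_i$ be the leading coefficient of $P_i$, and put $\Psi(X)=(c_iX_i^d+X_{i+1})_{i\bmod N}$. Take $\la_i=R^{d-1}$ for all $i$, with $R\to+\infty$. In the coordinates $X=x/R$ the map becomes
$$X\mapsto R^{d-1}\bigl(\Psi(X)+E_R(X)\bigr),$$
where $E_R$ has degree less than $d$ and coefficients $O(1/R)$. The points with bounded orbit, which include the support of the equilibrium measure, therefore stay in a fixed ball and approach the zeros of $\Psi$.

We have $\det D\Psi=d^N\prod c_iX_i^{d-1}-(-1)^N$. At a zero of $\Psi$, either $X=0$ or $\prod c_iX_i^{d-1}=(-1)^N$. So the determinant does not vanish at any zero, and $L(f_\la)=N(d-1)\log R+O(1)$. Corollary~\ref{conj} now applies.
\end{proof}

The last construction combines the commuting Latt\`es maps of Ghioca, Tucker and Zhang \cite{GTZ} with an exchange of factors, in the spirit of Pazuki \cite{Paz}.

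\begin{proof}[Proof of Proposition~\ref{counter}]
Let $E=\C/\Z[i]$, $\alpha=2+i$ and $\beta=2-i$. These two numbers induce commuting maps of degree $5$ on $\PP^1=E/\pm1$, defined over $\Qbar$. After rescaling one of them, their homogeneous lifts $F_\alpha,F_\beta:\C^2\to\C^2$ commute, so they have the same escape rate function $G$. For $x,y\in\C^2$ put
$$f[x:y]=[F_\alpha(x):F_\beta(y)],\qquad a[x:y]=[x:y],\qquad b[x:y]=[y:x].$$
Both marked points are automorphisms of $\PP^3$, so they are nondegenerate. The maps $f$ and $b\circ f\circ b$ commute, and so they have the same preperiodic points. Thus $a$ and $b$ are preperiodic at the same Zariski dense set of parameters.

Put $\Gamma_n=\{(x,F_\alpha^nx,F_\beta^nx):x\in\C^2\}\subset\C^6$. A relation satisfied by the orbit of $(a,b)$ gives a nonzero polynomial that vanishes on $\Gamma_n\times\Gamma_n$ for all $n$. A tensor product of injective linear maps is injective. So there would be nonzero polynomials $R_n(x,X,X')$ of bounded degree that vanish on $\Gamma_n$. By scaling $x$, we may assume for large $n$ that $R_n$ is homogeneous in $x$ and also in $(X,X')$. After normalizing and passing to a subsequence, $R_n\to R\ne0$, with $R$ homogeneous in the same way.

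The image of $\Gamma_n\setminus\{0\}$ in $\PP^1\times\PP^3$ lies in the compact set $\{G(X)=G(X')\}$, which is a circle bundle over $(\PP^1)^3$. Its projection to $(\PP^1)^3$ is the image of the subgroup $\{(z,\alpha^nz,\beta^nz)\}$ of $E^3$. None of $\alpha,\beta,\alpha/\beta$ is a root of unity. So by the Skolem--Mahler--Lech theorem, a nontrivial equation $p+p'\alpha^n+p''\beta^n=0$ over $\Z[i]$ holds for only finitely many $n$. By Weyl's criterion the subgroups equidistribute in $E^3$. It follows that $R$ has a zero on the circle above every point of $(\PP^1)^3$.

Over a suitable open set, with local holomorphic lifts $x,X,X'$, the nonzero roots of $R(x,X,\tau X')=0$ are finitely many holomorphic functions $\tau_i$. At each point one of them satisfies $\log|\tau_i|=G(X)-G(X')$. By Baire's theorem, a single $\tau_i$ does so on an open set. Then $G(X)$ is harmonic on an open subset of $\PP^1$. This is impossible, because the Julia set of a Latt\`es map is the whole sphere.
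\end{proof}

\end{document}
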